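\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\err}{err}
\title{Symmetry implies capacity}
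\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that doubly transitive binary linear codes achieve the Shannon capacity of every binary memoryless symmetric channel under optimal bitwise decoding. Symmetry was known to suffice on the erasure channel, but on the binary symmetric channel the existing proofs also need a nested structure, such as that of Reed--Muller codes. The theorem applies to extended BCH and quadratic residue codes, and its hypothesis is weak enough to include all cyclic codes of prime length. Following the work of Blachar, Hermon and Salez on cutoff, the proof treats the syndrome as an abelian random walk and lifts it to independent Poisson processes.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main result}
Let $C\subseteq\dF_2^n$ be a non-zero linear code of rate $R=\dim(C)/n$. A uniform codeword $\sX$ is sent through a \emph{binary memoryless symmetric} (BMS) channel $W$, with output $\sY$. Up to equivalence, such a channel treats each bit independently as follows: it draws a number $p\in[0,1/2]$ from a fixed law, flips the bit with probability $p$, and reveals both $p$ and the result. Its capacity is $\capa(W)=1-\EE[h_2(p)]$, where $h_2$ is the binary entropy. A constant $p$ gives the binary symmetric channel (BSC), and $p\in\{0,1/2\}$ gives the erasure channel.

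Suppose that $C$ is preserved by a transitive group $G$ of coordinate permutations, and fix a coordinate $o\in[n]$. The \emph{bit error probability}
\begin{equation}
\err(C,W):=\min_{\varphi}\mathbb P\left(\varphi(\sY)\ne \sX_o\right)
\end{equation}
does not depend on $o$. Writing $G_o$ for the stabilizer of $o$, we measure symmetry by
\begin{equation}
\Delta:=\min_{l\ne o}|G_o\, l|.
\end{equation}
The group is \emph{doubly transitive} exactly when $\Delta=n-1$.

\begin{theorem}[Symmetry implies capacity]\label{th:main}
Let $W$ be any BMS channel. Along any sequence of transitive binary linear codes with $\Delta\to\infty$ and $\limsup R<\capa(W)$, we have $\err(C,W)\to0$.
\end{theorem}

The rate condition is optimal, because $\err(C,W)\to 0$ forces $H(\sX|\sY)=o(n)$, whereas $H(\sX|\sY)\ge n(R-\capa(W))$.

\subsection{Implications for classical codes}
Extended primitive narrow-sense BCH codes and extended quadratic residue codes are doubly transitive \cite{MS}. A binary cyclic code of odd prime length is preserved by the maps $l\mapsto l+1$ and $l\mapsto 2l$, so it has $\Delta\ge\log_2n$. This gives the following statement.

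\begin{corollary}[Classical families]\label{co:families}
On every BMS channel and at every rate below capacity, the bit error probability vanishes as the length grows for extended primitive narrow-sense BCH codes, for all other affine-invariant codes, for extended quadratic residue codes, and for cyclic codes of prime length.
\end{corollary}

Theorem \ref{th:main} is about bit errors, and its proof gives no speed of convergence. In particular, we do not prove that the \emph{block} error probability of these codes vanishes. That stronger property does hold after a negligible loss of rate.

\begin{corollary}[Block errors]\label{co:block}
In the setting of Theorem \ref{th:main}, there are linear subcodes of codimension $o(n)$ whose maximum-likelihood block error probability tends to $0$.
\end{corollary}

\subsection{Related work}
Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU} proved that doubly transitive codes achieve capacity on the erasure channel. Kumar, Calderbank and Pfister \cite{KCP} then relaxed double transitivity to a condition on the orbits of a stabilizer, which we borrow. These proofs rest on sharp thresholds for monotone Boolean functions. Whether they extend beyond erasures, where monotonicity is lost, was asked from the start \cite{KMSU}.

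For Reed--Muller codes, capacity on all BMS channels was established by Reeves and Pfister \cite{RP} for bit errors, and by Abbe and Sandon \cite{AS} for block errors. Both arguments use the fact that a long Reed--Muller code can be punctured in many ways to shorter ones of almost the same rate. As noted in \cite{RP,PR}, they do not cover general doubly transitive codes. Without such nesting, the best method we know of transfers information from the erasure channel through weight enumerators \cite{HSS}; see also \cite{KH}. On the BSC it requires $R<1-\log_2(1+2\sqrt{p(1-p)})$, which is strictly below capacity.

Our starting point comes from a different subject. To prove cutoff on abelian groups, Blachar, Hermon and Salez \cite{BHS} write a random walk as the image of independent Poisson processes, and push a dimension-free inequality down to the group in order to control the fluctuations of the information content. We apply this idea to the syndrome of a code. Their particular weighted Poincar\'e inequality is not needed here. Instead we push down the whole Poisson chaos calculus, and show that the information content is asymptotically additive over coordinates.

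Three other ingredients are borrowed. The decomposition of polynomials into asymptotically Gaussian pieces is a variant of the regularity lemmas of De and Servedio \cite{DS}, Herry, Malicet and Poly \cite{HMP}, and Jones \cite{Jones}, which build on \cite{NP}. Using a little side information to stabilize a posterior is a standard device in inference; see \cite{Montanari}. Finally, the reduction from BMS channels to the BSC is classical \cite{WZ,Sasoglu}.

\section{Reduction to a zero--one law}
\subsection{The syndrome walk}
Let $(\eta^t_l)_{t\ge0}$, $l\in[n]$, be independent Poisson processes of rate $1$. We usually drop the superscript. The signs $z_l=(-1)^{\eta_l}$ have mean $\theta=e^{-2t}$, so they describe the noise of a BSC with $p=(1-\theta)/2$. If $s_l$ is the class of the $l$-th basis vector in $\dF_2^n/C$, the \emph{syndrome}
\begin{equation}
S_t:=\eta_1^ts_1+\cdots+\eta_n^ts_n
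\end{equation}
is an abelian random walk. Let $\mu_t$ be its law. Let $f=f(z)$ be the posterior mean of $(-1)^{\sX_o}$ given the outputs $\sY_{\sim o}$ at the other coordinates, when the zero word is sent. By linearity of the code,
\begin{equation}\label{nishimori}
m(t):=\EE[f^2]=\EE[f].
\end{equation}
Summing the law of the noise over a coset gives
\begin{equation}\label{def:r}
r_o=\frac{1-\theta z_of}{1+\theta z_of},\qquad\text{where}\qquad r_l:=\frac{\mu_t(S_t+s_l)}{\mu_t(S_t)}\in[\tanh t,\coth t].
\end{equation}
From now on we fix a sequence of codes with $\Delta\to\infty$ and a free ultrafilter on its index set. The symbols $\lim$, $o(\cdot)$ and the word \emph{bounded} refer to this ultrafilter.

\begin{theorem}[Zero--one law]\label{th:01}
For almost every $t>0$, we have $\lim m(t)\in\{0,1\}$.
\end{theorem}

We first deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{co:block}]
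Let $\iota_W(a)$ be the mutual information across $W$ when the input sign has mean $a$. By concavity, $\iota_W(a)\ge\capa(W)(1-|a|)$. Let $f_W$ be the analogue of $f$ for $W$. For every $E\subseteq[n]$, the chain rule and transitivity give
\begin{equation}\label{area}
I(\sX;\sY_E|\sY_{E^c})\ \ge\ \sum_{l\in E}I(\sX_l;\sY_l|\sY_{\sim l})\ \ge\ |E|\capa(W)\,\EE\left[1-|f_W|\right].
\end{equation}
Choose $\delta>0$, and a time $t$ allowed by Theorem \ref{th:01}, such that the corresponding BSC has capacity strictly between $\limsup R$ and $(1-\delta)\capa(W)$. Applied to this BSC with $E=[n]$, (\ref{area}) shows that $\lim m(t)>0$. Hence $\lim m(t)=1$, and $H(\sX|\sY)=o(n)$ on this BSC.

Let $W'$ be $W$ followed by an erasure of probability $\delta$. Mrs.\ Gerber's lemma \cite{WZ} states that $x\mapsto h_2(q\star h_2^{-1}(x))$ is convex, where $q\star p=q+p-2qp$. It implies $\iota_{W'}\ge\iota_{\rm BSC}$. Since $I(\sX;\sY)=I(\sX;\sY_{\sim l})+I(\sX_l;\sY_l|\sY_{\sim l})$, changing the channel at one coordinate at a time gives $H(\sX|\sY)=o(n)$ on $W'$. Now apply (\ref{area}) to $W$, with $E$ the erased set. We get
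\[
2\err(C,W)\le\EE[1-|f_W|]=o(1).
\]
The ultrafilter was arbitrary, so Theorem \ref{th:main} follows.

For the corollary, choose $k=o(n)$ with $k\gg1+H(\sX|\sY)$. By Markov's inequality, with high probability the transmitted word has posterior probability at least $2^{-k/2}$, so at most $2^{k/2}$ codewords are at least as likely. We may assume that zero was sent. Each competitor then satisfies $k$ random parity checks with probability $2^{-k}$, and a union bound concludes.
\end{proof}

Here is the plan for Theorem \ref{th:01}. In Section \ref{sec:limit}, the statistics of the noise that matter at $o$ become functions of $\eta_o$ and of a Gaussian sequence $L$, and the syndrome becomes a $\sigma$-field $\cA$ invariant under translations of $L$. In finite dimension, such a $\sigma$-field would describe a quotient group, and would therefore be invariant under $L\mapsto-L$. In Section \ref{sec:01} we prove a finiteness estimate which gives the same conclusion in our infinite-dimensional setting, and we show that this reflection symmetry forces $f$ to be constant.

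\subsection{Calculus on the Poisson space}
Constants may depend on $t$ and on the orders of tensors, but not on $n$. Tensors and matrices carry the Euclidean norm unless stated otherwise, and random ones carry its $L^2$ version. We call the positions of a tensor its \emph{slots}, and write $\otimes_j$ for contraction along $j$ slots.

Set $\tau_lg(\eta)=g(\eta+e_l)$ and $\nabla_l=\tau_l-1$. The identity $\EE[\eta_lg]=t\,\EE[\tau_lg]$ gives $\nabla_l^*=(\eta_l/t)\tau_l^{-1}-1$ and $[\nabla_l,\nabla_m^*]=\delta_{lm}/t$. For $\ba\in[n]^k$ and a $k$-tensor $P$, write
\[
\nabla_\ba=\nabla_{a_1}\cdots\nabla_{a_k},\qquad \nabla_P=\sum_\ba P_\ba\nabla_\ba,\qquad \cI_t(P)=\nabla_P^*1,\qquad \cI_t(P)\diamond g=\nabla_P^*g.
\]
The \emph{kernels} of $g$ are the symmetric tensors $\widehat g_k=(\EE\nabla_\ba g)_{\ba\in[n]^k}$. The chaos expansion \cite{LP} is the orthogonal decomposition
\begin{equation}\label{chaos}
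g=\sum_{k\ge 0}g_k,\qquad g_k=\frac{t^k}{k!}\cI_t(\widehat g_k),\qquad\|g_k\|^2=\frac{t^k}{k!}\|\widehat g_k\|^2.
\end{equation}
The operator $N=t\sum_l\nabla_l^*\nabla_l$ multiplies $g_k$ by $k$. For $d\in\mathbb Z$, put $\|g\|_{(d)}=\|(1+N)^{d/2}g\|$. The gradient $\nabla$ and the divergence $\nabla^*\omega=\sum_l\nabla_l^*\omega_l$ are bounded from $\|\cdot\|_{(d+1)}$ to $\|\cdot\|_{(d)}$, uniformly in $n$.

If $\eta,\eta'$ are independent with parameters $t,t'$, and $P,P'$ have orders $k,k'$, then
\begin{equation}\label{two}
\EE\left[\cI_t(P)(\eta)\,\cI_{t'}(P')(\eta')\,g(\eta+\eta')\right]=\langle P\otimes P',\widehat g_{k+k'}\rangle,
\end{equation}
the kernel being taken at time $t+t'$. In particular, for $s<t$, we have $\EE[\cI_s(P)|\eta^t]=\cI_t(P)$, and $\EE[g(\eta^t)|\eta^s]$ has the same kernels as $g$. Since $(\tau_l^*)^j\tau_l^j$ is a multiplication operator, we also have the product formula
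\begin{equation}\label{product}
\cI_t(P)\,g=\sum\ \sum_{\ba,\bb,\bc}P_{\ba\bb\bc}\,\nabla_\ba^*\nabla_\bc^*\nabla_\bb\nabla_\bc\, g,
\end{equation}
where the outer sum runs over the $3^k$ divisions of the slots into three groups. It implies that the $L^4$ and $L^2$ norms are comparable on each chaos, also for vector-valued functions.

Call a function \emph{invariant} if it depends only on $S_t$, and put $\Pi=\EE[\,\cdot\,|S_t]$. The point of the Poisson lift is that every $\nabla_P$ preserves invariance. Call a vector field $\omega=(\omega_l)_{l\in[n]}$ \emph{odd} if each $\omega_l$ is invariant and $\tau_l\omega_l=-\omega_l$. Gradients of invariant functions are odd. Since $\Pi\eta_l=tr_l$, every odd field satisfies
\begin{equation}\label{div}
\Pi\nabla^*\omega=-\rho\cdot\omega,\qquad\text{where }\rho_l:=1+r_l.
\end{equation}

All our objects are implicitly sequences. We write $x\approx y$ if $\lim\|x-y\|=0$. Bounded sequences modulo $\approx$ form a Hilbert space (the ultraproduct), in which closures and orthogonality are understood. A sequence $g$ is \emph{smooth} if every $\|g\|_{(d)}$ is bounded, and \emph{analytic} if $\|g_k\|$ decays exponentially in $k$, uniformly in $n$. By interpolation, a smooth $g\approx0$ tends to $0$ in every $\|\cdot\|_{(d)}$.

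\section{The Gaussian limit}\label{sec:limit}
\subsection{Admissible tensors}
The group $G$ acts on functions and tensors, and $\EE_\sigma$ denotes the average over $\sigma\in G$. For any such object $x$, put $\vec x=\sqrt{n/|G|}\,(\sigma x)_{\sigma\in G}$. The \emph{Jacobian} $\Jac g$ is the random $G\times[n]$ matrix with columns $\nabla_l\vec g$.

Let $\cM$ be the ultraproduct of random $G\times[n]$ matrices under the norm $n^{-1/2}\|\cdot\|$. Let $\cM_b\subseteq\cM$ be the closure of the set of sequences whose operator norm is bounded by a deterministic constant. Conditional expectations preserve $\cM_b$. So does the Markov operator $e^{-N}$, and so does each chaos projection, being a norm limit of polynomials in $e^{-N}$.

A bounded sequence $P$ of symmetric $k$-tensors is \emph{admissible} if
\begin{enumerate}[(a)]
\item for every $\varepsilon>0$, the orbit $G_oP$ is covered by boundedly many balls of radius $\varepsilon$;
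\item $\Jac\cI_t(P)\in\cM_b$.
\end{enumerate}
By (\ref{two}), condition (b) does not depend on $t$. Admissible $k$-tensors form a closed subspace, and $e_o$ is admissible. We also say that a tensor $P$ is \emph{spread} along $j$ given slots if there is a constant $\Lambda$ such that, for all tensors $X$,
\begin{equation}\label{spread}
n\,\EE_\sigma\|\sigma P\otimes_jX\|^2\le\Lambda\|X\|^2.
\end{equation}
When all slots are involved, we simply say that $P$ is spread. For example, $e_o$ is spread.

\begin{lemma}[Properties of admissible tensors]\label{lm:adm}
Let $P,P'$ be admissible, of orders $k,k'$.
\begin{enumerate}[(i)]
\item The symmetrization of $P\otimes P'$ is admissible. So is $P\otimes_jX$, for any bounded sequence $X$ of tensors of order $j<k$.
\item For $1\le j\le k$ and $\varepsilon>0$, there is $\widetilde P$ within $\varepsilon$ of $P$ which satisfies (a) and is spread along $j$ prescribed slots. If $j=k$, it can be taken admissible.
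\item For $1\le j\le\min(k,k')$, we have $\max_{\sigma\notin G_o}\|\sigma P\otimes_jP'\|=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Condition (a) is clear for the product. For the contraction, note that matrices of bounded Euclidean norm map the unit ball to sets with bounded covering numbers. For (b), take $\eta,\eta'$ independent with parameter $t$. By (\ref{two}), the Jacobians to be considered are linear combinations of
\begin{gather*}
\EE\left[\diag\big(\cI_t(\sigma P')(\eta')\big)_\sigma\,\Jac\cI_t(P)(\eta)\,\middle|\,\eta+\eta'\right],\\
\EE\left[\diag\big(\cI_t(\sigma X)(\eta')\big)_\sigma\,\Jac\cI_{2t}(P)(\eta+\eta')\,\middle|\,\eta\right],
\end{gather*}
and of the first expression with $P,P'$ exchanged. Both expressions are continuous in the scalar function for the $L^2$ norm, and in the matrix for the norm of $\cM$. The scalar function is bounded in $L^4$, so it can be truncated, and the matrix is in $\cM_b$. This proves (b).

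(ii) View $\vec P$ as a matrix with the $j$ slots on one side, and $\sigma$ and the remaining slots on the other. It is a multiple of the kernel of order $k-1$ of $\Jac\cI_t(P)$. If a random matrix $B$ has bounded operator norm, then so does its kernel, viewed in the same way. Indeed, by (\ref{two}), the value of this kernel at $x\in(\dR^n)^{\otimes j}$ and $y\in\dR^G\otimes(\dR^n)^{\otimes(k-j)}$ is
\[
\EE\left\langle\cI_{t/2}(y)(\eta'),\,B(\eta+\eta')\,\cI_{t/2}(x)(\eta)\right\rangle,
\]
where $\eta,\eta'$ have parameter $t/2$ and the first slots of $x$ and $y$ are left free. Thus $\vec P$ is within $\varepsilon\sqrt n/2$ of a matrix of bounded operator norm.

Let $E$ project the $j$ slots onto the singular vectors of $\vec P$ with singular value above $\sqrt\Lambda$. Its rank is $O(n/\Lambda)$, so $\|E\vec P\|\le\varepsilon\sqrt n$ for large $\Lambda$. As $E$ commutes with $G$, the tensor $\widetilde P=(1-E)P$ works. If $j=k$, this operation preserves symmetry and multiplies the Jacobian on the left by a projection, so it preserves (b).

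(iii) By (ii), we may assume (\ref{spread}). Suppose that $\|\sigma P\otimes_jP'\|\ge c>0$ with $\sigma\notin G_o$. By (a), a proportion of $G_o$ bounded away from $0$ moves $P$ by less than any given amount, and likewise for $P'$. Hence $\|\sigma'P\otimes_jP'\|\ge c/2$ on a proportion of the double coset $G_o\sigma G_o$ that is bounded away from $0$. This double coset has at least $\Delta|G|/n$ elements, which contradicts (\ref{spread}) because $\Delta\to\infty$.
\end{proof}

\subsection{Primitive tensors}
An admissible tensor of positive order is \emph{primitive} if it is orthogonal to all products of two admissible tensors of positive orders. By induction on the order, every admissible tensor lies in the closed span of the symmetrized products of countably many primitives. We call a primitive \emph{diffuse} if it has order at least $2$, or has order $1$ and is orthogonal to $e_o$.

\begin{lemma}[Diffuse primitives cannot be split]\label{lm:split}
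Let $P$ be a diffuse primitive. Divide its slots into three groups $\ba,\bb,\bc$, such that neither $\ba$ nor $\bb$ contains all slots. Uniformly over arrays $X$ with values in a Hilbert space,
\[
\Big\|\Big(\sum_\bb P_{\ba\bb\bc}X_{\bb\bc}\Big)_{\ba,\bc}\Big\|\le o(1)\|X\|.
\]
\end{lemma}
\begin{proof}
Suppose first that $\bc$ is empty. We must show that $\lim\langle P,Y\otimes Y'\rangle=0$ for all bounded $Y,Y'$ of positive orders. If not, replace $Y'$ by the contraction of $P$ with $Y$, and then $Y$ by the contraction of $P$ with the new $Y'$. The limit remains non-zero, and both tensors are now admissible by Lemma \ref{lm:adm}(i). This contradicts primitivity.

If $\bc$ is not empty, it suffices that $\max_l\|P\otimes_1e_l\|=o(1)$. For orders at least $2$, this is the previous case. For order $1$, it follows from Lemma \ref{lm:adm}(iii) with $P'=e_o$, and from $P\perp e_o$.
\end{proof}

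Let $P^1,P^2,\ldots$ be a finite or countable orthogonal family of diffuse primitives, of orders $k_i$, with $k_i!\|P^i\|^2=1$. Set
\[
A_i=t^{k_i/2}\nabla_{P^i},\qquad L_i=A_i^*1,\qquad \langle v,w\rangle_*=\sum_ik_iv_iw_i,
\]
and let $\ell^2_*$ be the space of sequences with $|w|_*<\infty$. For a multi-index $\nu$, put
\[
|\nu|=\sum_i\nu_i,\qquad \deg\nu=\sum_ik_i\nu_i,\qquad H_\nu=(A^\nu)^*1/\sqrt{\nu!}.
\]
Let $\dH$ be the closure of the set of polynomials in $\eta_o,L_1,L_2,\ldots$

\begin{proposition}[Gaussian model]\label{pr:model}
The space $\dH$ is the $L^2$ space of a Poisson variable $\eta_o$ and an independent standard Gaussian sequence $L$. Under this identification:
\begin{enumerate}[(i)]
\item The $H_\nu$ are the normalized Hermite polynomials. On smooth elements, $A_i$ acts as $\partial_i=\partial/\partial L_i$, and $\tau_o$ shifts $\eta_o$.
\item Composition with Lipschitz functions is respected.
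\item The map $\Theta\mapsto\sqrt t\sum_i\Theta_i\nabla L_i$ extends to an isometry on $L^2(\eta_o,L;\ell^2_*)$ which respects multiplication by bounded functions. For smooth $g\in\dH$, we have $(\nabla_lg)_{l\ne o}\approx\sum_i\partial_ig\,\nabla L_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $P^0=e_o$ and $A_0=\sqrt t\,\nabla_o$. The commutator $[A_i,A_j^*]$ is a sum of normally ordered operators whose coefficients are contractions of $P^i$ with $P^j$. By Lemma \ref{lm:split}, only the full contraction survives. The same lemma removes all terms but two from (\ref{product}). Hence, as operators on smooth sequences,
\[
[A_i,A_j^*]\approx\delta_{ij},\qquad L_i\approx A_i+A_i^*\quad(i\ge1),\qquad \eta_o=(\sqrt t+A_0^*)(\sqrt t+A_0).
\]
Moreover the $A_i$ commute and annihilate $1$. These are the relations of the Poisson--Gaussian model, and they determine all joint moments. This gives the identification and (i).

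The limit law is determined by its moments, so $(\eta_o,L)$ converges in law. For polynomials $g,g'$ and a Lipschitz function $\varphi$, the norm $\|\varphi(g)-g'\|$ therefore converges to its value in the model. By density, this proves (ii).

Next, (\ref{product}) and Lemma \ref{lm:split} give $t\,\nabla L_i\cdot\nabla L_j\approx k_iA_iL_j\approx k_i\delta_{ij}$. Together with convergence in law, this yields the first part of (iii), first for polynomial $\Theta$ and then by density. The second part follows from
\begin{equation}\label{leibniz}
\nabla_l(gh)=h\nabla_lg+g\nabla_lh+\nabla_lg\,\nabla_lh,
\end{equation}
whose last term is negligible for polynomials because $\max_l\|\nabla_lL_i\|=o(1)$.
\end{proof}

If $g\in\dH$ is analytic, then $\|\partial^\alpha g\|^2+\EE|\partial\partial^\alpha g|_*^2\le\Lambda^{1+|\alpha|}|\alpha|!$ for some $\Lambda$, where $\partial=(\partial_i)_{i\ge1}$. Approximating $g$ by polynomials, we deduce that for finitely supported $v$,
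\begin{equation}\label{taylor}
g(\eta_o,L+v)=\sum_\alpha\frac{v^\alpha}{\alpha!}\,\partial^\alpha g(\eta_o,L)
\end{equation}
in $L^2$. The same expansion holds for $\partial g$, with values in $\ell^2_*$.

\subsection{Projection onto the syndrome}
We now show that conditioning on the syndrome preserves admissibility.

\begin{lemma}[Typical times]\label{lm:generic}
Let $P$ be admissible, and put $U_t=\Pi\,\cI_t(P)$. For almost every $t$:
\begin{enumerate}[(i)]
\item The functions $g^\varepsilon=\EE[U_{t+\varepsilon}|\eta^t]$ are invariant and analytic. As $\varepsilon\to0$, they converge to $U_t$, and $\lim\|g^\varepsilon\|_{(1)}$ stays bounded.
\item All kernels of $U_t$ are admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $p_t=\cI_t(P)(\eta^t)$. For $s<t$, we have $\EE[U_s|S_t]=U_t$. Hence $v(t)=\lim\|U_t\|^2$ is non-increasing, and $\lim\|U_s-U_t\|^2=v(s)-v(t)$. Fix a time $t$ at which $v$ is differentiable.

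The function $g^\varepsilon$ has the same kernels as $U_{t+\varepsilon}$. By Pythagoras' theorem and (\ref{chaos}),
\[
v(t)-v(t+\varepsilon)=\lim\Big(\|g^\varepsilon-U_t\|^2+\sum_q\big((1+\varepsilon/t)^q-1\big)\|g_q^\varepsilon\|^2\Big).
\]
The left side is $O(\varepsilon)$, which proves (i). It follows that $J:=\sum_q\Jac(U_t)_q$ converges in $\cM$, and that $\Jac g^\varepsilon\to J$ weakly. Condition (a) passes to the kernels of $U_t$, because $\Pi$ commutes with $G$. It remains to show that $J\in\cM_b$. Put $\psi=p_t-U_t$.

\emph{Step 1: the error $\psi$ has no low-rank part.} Let $Q=Q_\Lambda$ be $G\times G$ matrices depending only on $S_t$, with $0\preceq Q\preceq1$ and $\EE\Tr Q=O(n/\Lambda^2)$. We claim that
\begin{equation}\label{lowrank}
\lim n^{-1}\|Q\vec\psi\|^2\longrightarrow0\qquad\text{as }\Lambda\to\infty.
\end{equation}
Let $\zeta=\eta^t-\eta^{t-\varepsilon}$ and $Z=\EE[p_t|S_t,\zeta]$. Since $U_{t-\varepsilon}=\EE[p_{t-\varepsilon}|S_t,\zeta]$, we have $\lim\|Z-U_t\|\to0$ as $\varepsilon\to0$. It therefore suffices to treat $p_t-Z$ in place of $\psi$, with $\varepsilon$ fixed.

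The function $y=\cI_\varepsilon(P)(\zeta)$ satisfies $\EE[y|\eta^t]=p_t$. Given $\eta^t$, the vector $\zeta$ is obtained by keeping each point independently with probability $\varepsilon/t$. By optimality of $Z$ and the Efron--Stein inequality,
\[
\|Q(\vec p_t-\vec Z)\|^2\le\|Q(\vec p_t-\vec y)\|^2\le\frac\varepsilon t\,\big\|Q\,(\Jac y)\diag(\eta^{t-\varepsilon})^{1/2}\big\|^2.
\]
By (b) and independence, the matrix to the right of $Q$ can be approximated, in the norm $n^{-1/2}\|\cdot\|$, by matrices $B$ of bounded operator norm. For these, $\|QB\|^2=O(n/\Lambda^2)$. This proves (\ref{lowrank}).

\emph{Step 2: passing to the gradient.} Let $g$ be smooth and invariant, and take
\[
\Omega=\Jac g,\qquad Q=\Omega\Omega^\top(\Lambda^2+\Omega\Omega^\top)^{-1}.
\]
Let $V$ be the matrix with columns $(\tau_lQ)\Omega e_l=-\tau_l(Q\Omega e_l)$. Since $\nabla_l(Q\vec\psi)=(\tau_lQ)\nabla_l\vec\psi+(\nabla_lQ)\vec\psi$ and $\Pi\vec\psi=0$,
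\begin{equation}\label{ibp}
\EE\langle Q\vec\psi,N\vec g\rangle=t\,\EE\langle\Jac\psi,V\rangle.
\end{equation}
A Lipschitz function applied to symmetric matrices is Lipschitz for the Euclidean norm, with the same constant. Applying this to the symmetric dilation of $\Omega$, we see that $\Omega\mapsto Q\Omega$ and $\Omega\mapsto\Lambda Q$ have Lipschitz constants $O(1)$.

The first bound and (\ref{def:r}) give $\|V\|_{(1)}=O(\sqrt n)$. By (i), we may therefore expand $\psi$ into chaoses in (\ref{ibp}), and (\ref{lowrank}) yields
\[
\langle\Jac p_t-J,V\rangle_{\cM}\longrightarrow0\qquad\text{as }\Lambda\to\infty.
\]
By the second bound, column $l$ of $V-Q\Omega$ has length at most $|\Omega e_l|\min\{1,O(|\nabla_l\Omega|/\Lambda)\}$. By transitivity, $\nabla_l\Omega$ is bounded in $L^2$ and $\Omega e_l$ is smooth, so that $|\Omega e_l|^2$ is uniformly integrable. Hence $V-Q\Omega\to0$ in $\cM$.

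Finally, $\Omega-Q\Omega$ has operator norm at most $\Lambda$, while $Q\Omega$ has expected trace norm $O(n/\Lambda)$. Thus $Q\Omega$ converges weakly to the projection of $\Omega$ onto $\cM_b^\perp$. As $\Jac p_t\in\cM_b$, we conclude that the projection of $J$ onto $\cM_b^\perp$ is orthogonal to $\Jac g$. Taking $g=g^\varepsilon$ and $\varepsilon\to0$ shows that this projection is zero.
\end{proof}

\begin{proposition}[The limiting syndrome]\label{pr:field}
One can choose the family $(P^i)$ and a set $\cT\subseteq(0,\infty)$ of full measure so that the following holds for $t\in\cT$.
\begin{enumerate}[(i)]
\item The operator $\Pi$ preserves $\dH$, and acts on it as $\EE[\,\cdot\,|\cA]$ for some $\sigma$-field $\cA\subseteq\sigma(z,L)$, where $z=(-1)^{\eta_o}$.
\item The $\sigma$-field $\cA$ is invariant under $z\mapsto-z$, and under $L\mapsto L+v$ for every $v\in\ell^2$.
\item For every polynomial $g\in\dH$, we have $\sum_qq\lim\|(\Pi g)_q\|^2<\infty$.
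\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lm:generic}(i), the kernels of $U_t$ are right-continuous at typical times. As $t$ ranges over these times, they therefore span a separable space, which is generated by countably many primitives. Start from $e_o$. At each stage, apply this remark to all symmetrized products of the primitives obtained so far, and enlarge the orthogonal family accordingly. Let $\cT$ consist of the times that are typical for all products met during countably many stages.

Then $\Pi\dH\subseteq\dH$, and (iii) holds. The closed space $\Pi\dH$ contains the constants and is stable under $g\mapsto|g|$, by Proposition \ref{pr:model}(ii). So it has the form $L^2(\cA)$. The analytic invariant functions $g^\varepsilon$ with $t+\varepsilon\in\cT$ span a dense subspace of it. For such a function $g$, we have $\tau_o^2g=g$, and both $\tau_og$ and $\partial^\alpha g\approx A^\alpha g$ are invariant. By (\ref{taylor}), its finitely supported translates are $\cA$-measurable. By the Cameron--Martin formula, translation is continuous in probability, both in the function and in $v\in\ell^2$. This proves (i) and (ii).
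\end{proof}

Fix $t\in\cT$ for the rest of the paper, and define
\begin{equation}
u_i:=\Pi L_i,\qquad b_\nu:=\big(\EE[H_\nu u_i]\big)_{i\ge1}.
\end{equation}
Write $\tau_v$ for translation of $L$ by $v$, and $\mathcal E_v=e^{-v\cdot L-|v|^2/2}$. Since $\cA$ is invariant, Bayes' formula gives, for functions $g$ of $(z,L)$,
\begin{equation}\label{bayes}
\tau_v\Pi g=\frac{\Pi(\mathcal E_v\,\tau_vg)}{\Pi\mathcal E_v},\qquad \tau_o\Pi g=\frac{\Pi(\eta_o\,\tau_og)}{\Pi\eta_o}.
\end{equation}
Differentiate the first identity at $v=0$, for $g=L_j$ and for $g=\EE[\eta_o|z]$. Using the second identity and $\Pi\eta_o=tr_o$, we obtain
\begin{equation}\label{closed}
\partial_iu_j=\partial_ju_i,\qquad u_i-\tau_ou_i=\frac{\partial_ir_o}{r_o}.
\end{equation}

Let $\cW$ be the linear space of those $w\in\ell^2_*$ for which $\sum_iw_i\nabla L_i$ is represented by a smooth odd field. These are the directions in which (\ref{div}) can be used.

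\begin{lemma}[Observable directions]\label{lm:W}
For every $\nu\ne0$, the vector $b_\nu$ lies in the closure of $\cW$ in $\ell^2_*$.
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the closed space of those $\Theta\in L^2(\cA;\ell^2_*)$ for which $\sum_i\Theta_i\nabla L_i$ has an odd representative $\omega$. We may take $\omega_o=0$.

We first check that $\mathcal V$ is stable under multiplication by a bounded $\cA$-measurable function. Represent the latter by a bounded invariant $h$. The field $\frac12(h+\tau_lh)\omega_l$ is odd, and differs from $h\omega_l$ by $\frac12(\nabla_lh)\omega_l$. Approximating $h$ by polynomials and using $\EE|\tau_lg|=O(\|g\|)$, we get $\max_{l\ne o}\|\nabla_lh\|=o(1)$. Approximating $\omega$ by a field of bounded degree and using its $L^4$ bound, we see that the difference is negligible.

Next, let $g\in\dH$ be analytic and invariant. We claim that the constant vector $\EE[\partial g]$ belongs to $\mathcal V$. By Proposition \ref{pr:model}(iii), $\mathcal V$ contains every $\partial\partial^\alpha g$. Let $\Theta\in L^2(\cA;\ell^2_*)$ be orthogonal to $\mathcal V$. By the previous paragraph, $\langle\Theta,\partial\partial^\alpha g\rangle_*=0$ almost surely. By (\ref{taylor}), for each $v\in\dR^d$,
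\[
\langle\Theta(z,L),\partial g(z,L+v)\rangle_*=0\qquad\text{almost surely.}
\]
By Fubini's theorem, we may integrate out the first $d$ Gaussian arguments of $\partial g$. Letting $d\to\infty$ gives $\langle\Theta,\EE[\partial g|z]\rangle_*=0$. The same argument for $\tau_og$ handles the other value of $z$, so $\Theta\perp\EE[\partial g]$. The claim follows.

Now write $\nu=\alpha+e_j$, and let $g^\varepsilon\to u_j$ be as in Lemma \ref{lm:generic}, with $t+\varepsilon\in\cT$. Pick $s\in\cT\cap(t,t+\varepsilon)$. Then $A^\alpha g^\varepsilon=\EE[g|\eta^t]$ for an analytic invariant $g$ at time $s$. By the claim, the gradient of the projection of $g$ onto the span of the $L_i$ has an odd representative at time $s$. The operator $\EE[\,\cdot\,|\eta^t]$ preserves kernels, so it commutes with this projection and with $\nabla$. It also turns odd fields into smooth odd fields. Thus $w^\varepsilon:=\EE[\partial\partial^\alpha g^\varepsilon]\in\cW$.

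The norms $|w^\varepsilon|_*^2\le\alpha!\,\EE|\partial g^\varepsilon|_*^2$ stay bounded. So $w^\varepsilon$ converges weakly to $\EE[\partial\partial^\alpha u_j]$, which equals $\sqrt{\nu!}\,b_\nu$ by (\ref{closed}). Here expectations of derivatives are understood as Hermite coefficients.
\end{proof}

\section{Proof of the zero--one law}\label{sec:01}
\subsection{Averaging over the group}
Define $\Xi X=\sqrt n\,\EE_\sigma[\sigma X]$. If $P$ is spread, then duality and (\ref{spread}) give
\begin{equation}\label{bessel}
\|\Xi(P\otimes Y)\|\le\sqrt\Lambda\,\|Y\|\qquad\text{for all }Y.
\end{equation}
A \emph{block tensor} is obtained by partitioning the slots into at least three blocks and placing an admissible tensor on each block, at least one of these factors being spread.

\begin{lemma}[Three blocks]\label{lm:three}
Let $X,X'$ be block tensors on the same slots. Suppose that no block of $X$ and block of $X'$ together cover all slots. Then
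\[
\langle\Xi X,\Xi X'\rangle=\frac1{|G_o|}\sum_{\sigma\in G_o}\langle\sigma X,X'\rangle+o(1).
\]
\end{lemma}
\begin{proof}
Join a block of $X$ to a block of $X'$ when they intersect. This bipartite graph has no vertex cover of size $2$. By K\H{o}nig's theorem, it has a matching of size $3$. Call the matched factors $Y_a,Y_a'$, for $a=1,2,3$, and let $M_a(\sigma)$ be the norm of the contraction of $\sigma Y_a$ with $Y_a'$ along their common slots. Contracting the remaining factors one at a time, we get
\[
|\langle\sigma X,X'\rangle|=O\big(M_1(\sigma)M_2(\sigma)M_3(\sigma)\big).
\]
Label the pairs so that $X$ has a spread factor other than $Y_1,Y_2$. By (\ref{bessel}), both sides of the desired identity are continuous in $Y_1,Y_2$. By Lemma \ref{lm:adm}(ii), we may thus assume that these two are spread along the common slots. Then $n\EE_\sigma[M_1M_2]=O(1)$ by the Cauchy--Schwarz inequality. Since $M_3=o(1)$ outside $G_o$ by Lemma \ref{lm:adm}(iii), only $G_o$ contributes to $\langle\Xi X,\Xi X'\rangle=n\EE_\sigma\langle\sigma X,X'\rangle$.
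\end{proof}

\subsection{The limiting syndrome is almost linear}
The aim of this section is the following estimate. It holds because the non-linear parts of $u$ at the $n$ different coordinates are all encoded in the single field $r$, whose energy is $O(n)$.

\begin{proposition}[Finite non-linearity]\label{pr:finite}
We have $\sum_{|\nu|\ge2}|b_\nu|^2<\infty$.
\end{proposition}

We begin by expressing $b_\nu$ in terms of $r$. Given $\varepsilon>0$, use Lemma \ref{lm:adm}(ii) to choose spread admissible tensors $\widetilde P^i$ within $\varepsilon$ of $P^i$, and define $\widetilde A_i$ and $\widetilde H_\nu$ accordingly.

\begin{lemma}[Hermite coefficients]\label{lm:coef}
Let $|\nu|\ge2$ and $w\in\cW$, with smooth odd representative $\omega$. Then $\widetilde A^\nu r$ is bounded in $\|\cdot\|_{(-\deg\nu)}$, and as $\varepsilon\to0$,
\[
\langle b_\nu,w\rangle_*=-t\lim\EE\big[r\cdot(\widetilde H_\nu\diamond\omega)\big]+O(\varepsilon).
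\]
\end{lemma}
\begin{proof}
We need two bounds. First, suppose that $\widetilde P$ is spread along the $j\ge1$ slots $\ba,\bc$. Then
\begin{equation}\label{bound1}
\sum_{\bb,\bc}\Big\|\sum_\ba\widetilde P_{\ba\bb\bc}\nabla_\ba\nabla_\bc\,\rho\Big\|^2_{(-j)}=O(1).
\end{equation}
Indeed, the field $\rho$ is fixed by $G$, so we may replace $\widetilde P$ by $\sigma\widetilde P$ and average. Applying (\ref{spread}) for each value of $\bc$ bounds the left side by $(\Lambda/n)\|\nabla^j\rho\|_{(-j)}^2$, and $\|\rho\|^2=O(n)$. In particular, this gives the assertion on $\widetilde A^\nu r$.

Second, for tuples $\ba,\bb$ of given lengths, there is $d$ such that every odd field $\omega$ satisfies
\begin{equation}\label{bound2}
\sum_{\ba,\bb}\big(\EE[\nabla_\ba\rho\cdot\nabla_\bb\omega]\big)^2=O\big(\|\omega\|_{(d)}^2\big).
\end{equation}
To see this, note that $\tau_m^2\omega=\omega$, whence
\[
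\nabla_m\rho\cdot\omega=\nabla_m(\rho\cdot\omega)+\rho\cdot\nabla_m\omega+\nabla_m(\rho\cdot\nabla_m\omega).
\]
Iterating, we write the array in (\ref{bound2}) as a finite sum of sub-arrays of arrays of the form $\EE[\nabla_{\ba'}(\rho\cdot\nabla_{\bb'}\omega)]$. The field $\nabla_{\bb'}\omega$ is odd, so $\|\rho\cdot\nabla_{\bb'}\omega\|\le\|\nabla^*\nabla_{\bb'}\omega\|$ by (\ref{div}). Now (\ref{bound2}) follows from (\ref{chaos}).

For our field $\omega$, we have $t\nabla^*\omega\approx\sum_ik_iw_iL_i$ and $A_i\omega\approx0$. By (\ref{div}),
\[
\sqrt{\nu!}\,\langle b_\nu,w\rangle_*=-t\lim\EE[A^\nu(\rho\cdot\omega)].
\]
Expand the right side by (\ref{leibniz}). In each term, each slot of each factor $P^i$ acts on $\rho$ only, on $\omega$ only, or on both. There are three cases.

If some factor acts entirely on $\omega$ only, the term vanishes, by (\ref{bound2}) applied to $A_i\omega$.

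Suppose next that there is no such factor, and that some factor $P'$ does not act entirely on $\rho$ only. Since $|\nu|\ge2$, there is another factor $P$, and at least one of its slots acts on $\rho$. By (\ref{bound2}), we may replace $P$, at an arbitrarily small cost, by a tensor spread along the slots that act on $\rho$. By (\ref{bound1}), its action on $\rho$ is then bounded in a norm of negative order, and so are all further derivatives of the result. By Lemma \ref{lm:split}, the action of $P'$ on the derivatives of $\omega$ tends to $0$ in every norm $\|\cdot\|_{(d)}$. So this term vanishes too.

The only remaining term is $\EE[A^\nu r\cdot\omega]$. By (\ref{bound2}), it changes by $O(\varepsilon)$ when $A^\nu$ is replaced by $\widetilde A^\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:finite}]
Write $k(\nu)=\max\{k_i:\nu_i>0\}$. Fix an integer $d\ge2$, a finite set of multi-indices with $k(\nu)<d\le\deg\nu$, and vectors $w_\nu\in\cW$ with fields $\omega_\nu$. Since $N\widetilde H_\nu=(\deg\nu)\widetilde H_\nu$, Lemma \ref{lm:coef} gives
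\[
\sum_\nu\deg\nu\,\langle b_\nu,w_\nu\rangle_*=-t^2\lim\EE\langle\nabla r,\Theta\rangle+O(\varepsilon),\qquad\Theta_{lm}:=\sum_\nu\nabla_m\widetilde H_\nu\diamond\omega_{\nu,l}.
\]
For fixed $\varepsilon$, the first assertion of that lemma lets us replace each $\omega_\nu$ by a finite partial sum of $\sum_iw_{\nu,i}\nabla L_i$, at an arbitrarily small cost. Then $\Theta$ has bounded degree. As $\nabla r$ is fixed by $G$, Proposition \ref{pr:field}(iii) for $g=\eta_o$ gives
\[
\lim|\EE\langle\nabla r,\Theta\rangle|=\lim n^{-1/2}|\EE\langle\nabla r,\Xi\Theta\rangle|\le c\lim\|\Xi\Theta\|,
\]
where $c$ depends on none of the above choices.

Each kernel of $\Theta$, with $l$ and $m$ counted as slots, is a finite combination of block tensors. In each of them, one block contains $l$. The other blocks each have fewer than $d$ slots, while their union has at least $d$ slots and contains $m$. Two blocks taken from two such tensors cannot cover all slots. Indeed, one of them would contain $l$, and the other would then contain $m$ and have at least $d$ slots. Lemma \ref{lm:three} therefore gives $\lim\|\Xi\Theta\|\le\lim\|\Theta\|$.

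Up to $O(\varepsilon)$, we may compute $\|\Theta\|$ with $H_\nu$ in place of $\widetilde H_\nu$. By Lemma \ref{lm:split}, only the pairings of whole factors contribute, and the two factors carrying $l$ must be paired together. Hence
\[
t^2\lim\|\Theta\|^2\le\sum_\nu\deg\nu\,|w_\nu|_*^2+O(\varepsilon).
\]
Let $\varepsilon\to0$, and then let $w_\nu\to b_\nu$ using Lemma \ref{lm:W}. We obtain, for every $d\ge2$,
\[
\sum_{\nu:\ k(\nu)<d\le\deg\nu}\deg\nu\,|b_\nu|_*^2\le c^2t^2.
\]
Multiplying by $1/(d(d-1))$ and summing over $d$ yields
\begin{equation}\label{weighted}
\sum_{|\nu|\ge2}\frac{\deg\nu-k(\nu)}{k(\nu)}\,|b_\nu|_*^2\le c^2t^2.
\end{equation}
By (\ref{closed}), there are numbers $\lambda_\alpha$ such that $b_{\nu,i}=\sqrt{\alpha_i}\,\lambda_\alpha$ whenever $\alpha=\nu+e_i$. The weight in (\ref{weighted}) is at least $(|\alpha|-2)/\deg\alpha$, and $\sum_ik_i\alpha_i=\deg\alpha$. Therefore
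\[
\sum_{|\nu|\ge2}|b_\nu|^2=\sum_{|\alpha|\ge3}|\alpha|\lambda_\alpha^2\le3\sum_{|\alpha|\ge3}(|\alpha|-2)\lambda_\alpha^2\le3c^2t^2.\qedhere
\]
\end{proof}

\subsection{Reflection symmetry}
The next step takes place entirely in the limiting model.

\begin{proposition}[Reflection]\label{pr:even}
The $\sigma$-field $\cA$ is invariant under $(z,L)\mapsto(z,-L)$. Consequently, $r_o=\Pi\eta_o/t$ is an even function of $L$.
\end{proposition}
\begin{proof}
Let $B_{ij}=\EE[u_iL_j]=\EE[u_iu_j]$, so that $0\preceq B\preceq1$, and put $\xi=u-BL$. Proposition \ref{pr:finite} controls the average of $\xi$ over $z$. Its dependence on $z$ is controlled by (\ref{closed}) and Proposition \ref{pr:field}(iii). Thus $\EE|\xi|^2<\infty$. Since $\EE[\xi\xi^\top]=B-B^2$ has finite trace, $B$ has an orthonormal basis of eigenvectors. We use this basis from now on, and call the eigenvalues $\beta_i$.

Let $(z,L)$ and $(z',L')$ be conditionally independent copies given $\cA$. Put
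\[
M=\frac{L+L'}2,\qquad\cK=\sigma(z,z',L-L'),\qquad\gamma=\bigotimes_i\mathcal N\Big(0,\frac1{2-\beta_i}\Big).
\]
We claim that the conditional law of $M$ given $\cK$ is almost surely equivalent to $\gamma$. By (\ref{bayes}), first for product functions and then for all bounded $h$,
\begin{equation}\label{quasi}
\EE[h(z,L,z',L')]=\EE\left[h(z,L+v,z',L'+v)\,\frac{\mathcal E_v(L)\mathcal E_v(L')}{\Pi\mathcal E_v}\right].
\end{equation}
We may differentiate at $v=0$, since $1/\Pi\mathcal E_v\le\Pi(1/\mathcal E_v)$ has all moments. The two copies share the same $u$, so $u=BM+\bar\xi$ with $\bar\xi=(\xi+\xi')/2$. For smooth compactly supported $h$ on $\dR^d$ and $i\le d$, we get
\[
\EE\big[\partial_ih(M_1,\ldots,M_d)\,\big|\,\cK\big]=\EE\big[h(M_1,\ldots,M_d)\big((2-\beta_i)M_i-\bar\xi_i\big)\,\big|\,\cK\big].
\]
Hence every finite-dimensional marginal of the conditional law has Fisher information at most $\EE[|\bar\xi|^2|\cK]$ relative to $\gamma$. By the Gaussian logarithmic Sobolev inequality \cite{Gross}, its relative entropy is at most half this quantity, whatever $d$. So the conditional law is absolutely continuous with respect to $\gamma$. By (\ref{quasi}), the set where its density is positive is invariant under finitely supported translations, up to null sets. Kolmogorov's zero--one law gives the claim.

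As $\gamma$ is symmetric, almost sure statements survive the change $M\mapsto-M$, that is, $(L,L')\mapsto(-L',-L)$. Let $g$ be $\cA$-measurable. Then so is $\tau_og$, and $g(\pm z,L)=g(\pm z',L')$ almost surely. It follows that $g(\pm z,-L')=g(\pm z',-L)$. Choosing the sign $zz'$, we find
\[
g(z',-L')=g(z,-L)\qquad\text{almost surely.}
\]
A function that agrees on two conditionally independent copies is $\cA$-measurable. So the reflection preserves $\cA$. It also preserves the measure, and hence commutes with $\Pi$.
\end{proof}

\subsection{Additivity of the information content}
It remains to use the fact that $\log r$ is the gradient of $\log\mu_t(S_t)$.

\begin{proof}[Proof of Theorem \ref{th:01}]
Fix $q\ge1$, and let $T$ be the kernel of order $q+1$ of $\log\mu_t(S_t)$. This tensor is symmetric and fixed by $G$. Its slice $T_o=T\otimes_1e_o$ is the kernel of order $q$ of $\log r_o$. Whichever slot we choose for $e_o$, we have
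\begin{equation}\label{slice}
T=\sqrt n\,\Xi(e_o\otimes T_o).
\end{equation}
Since $\log r_o\in\dH$, the tensor $T_o$ is an orthogonal series of symmetrized products of $e_o$ and the $P^i$. By Proposition \ref{pr:even}, each product that occurs has an even number of diffuse factors.

Suppose that some diffuse primitive occurs, and choose one of minimal order. Take a product in which it occurs, and add a factor $e_o$. This gives a block tensor $X$ with $\lim\langle T,X\rangle\ne0$. Let $D$ be the block of the chosen primitive, and pick a slot $x\in D$. Use (\ref{slice}) with $e_o$ in slot $x$, and expand $T_o$, as (\ref{bessel}) allows. We find a block tensor $X'$ with
\[
\lim\langle\Xi X,\Xi X'\rangle\ne0,
\]
which consists of $e_o$ in slot $x$ and of a product occurring in $T_o$ in the other slots. For $\sigma\in G_o$, the tensor $\sigma X$ has a diffuse factor at $x$. So $\langle\sigma X,X'\rangle=o(1)$ uniformly, by Lemma \ref{lm:split}. By Lemma \ref{lm:three}, some block $E$ of $X$ and some block $E'$ of $X'$ must cover all slots.

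The block $E'$ contains at least two blocks of $X$, so it is not a singleton. It therefore carries a diffuse factor, and $x\notin E'$. Hence $x\in E$, which means that $E=D$. By evenness, $X'$ has a second diffuse factor. Its block avoids both $E'$ and $x$, so it lies in $D\setminus\{x\}$. This contradicts minimality.

Thus no diffuse primitive occurs, for any $q$, and $r_o$ is asymptotically a function of $\eta_o$ alone. By (\ref{def:r}), so is $f$. But $f$ is independent of $\eta_o$, so its variance tends to $0$. By (\ref{nishimori}), this variance is $m(t)(1-m(t))$. Hence $\lim m(t)\in\{0,1\}$ for every $t\in\cT$.
\end{proof}

\end{document}
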